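\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, margin=2.8cm]{geometry}
\usepackage{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\trd}{trd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{An asymptotically sharp Elekes-Szab\'o Theorem\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-40pt}
\begin{abstract}
Let $F\in\C[x_1,\dots,x_k]$ be an irreducible polynomial, and let $A_1,\dots,A_k\subset\C$ be sets of size $n$.
We prove that, for every $m$, the number of zeros of $F$ in $A_1\times\dots\times A_k$ is $O(n^{k-2+18/(m+7)})$, unless a local change of each coordinate turns $F=0$ into an equation in $m$ linear forms.
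The power saving over the trivial bound $O(n^{k-1})$ thus tends to $1$, which is best possible.
For symmetric $F$ we obtain the bound $O(n^{k-2+18/k})$, with the group-related form of Elekes and Szab\'o as the only exception.
We deduce that a symmetric real polynomial in $k$ variables that is neither additive nor multiplicative takes $\Omega(n^{2-18/k})$ values on such a product, and that $n$ points on an irreducible curve spanning $\C^d$ determine $O(n^{d-1+18/d})$ cohyperplanar $(d+1)$-tuples, unless the curve has degree $d+1$.
In each of these bounds the exponent is optimal up to the term that tends to zero.
\end{abstract}

\section{Introduction}

By the Schwartz-Zippel lemma, the zero set $Z(F)$ of a nonzero polynomial $F\in\C[x_1,\dots,x_k]$ contains $O(n^{k-1})$ points of a Cartesian product of $k$ sets of size $n$.
This is attained when $F$ is \emph{special}, meaning that $Z(F)$ is locally given by
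\begin{equation}\label{eq:special}
\varphi_1(x_1)+\dots+\varphi_k(x_k)=0,
\end{equation}
with one-to-one analytic functions $\varphi_i$.
Following Elekes and R\'onyai \cite{ER00}, Elekes and Szab\'o \cite{ES12} showed for $k=3$ that every other irreducible $F$ that involves all the variables satisfies a bound $O(n^{k-1-\eta})$ with a \emph{power saving} $\eta>0$.
Raz, Sharir, and De Zeeuw obtained $\eta=1/6$ for $k=3$ \cite{RSZ16} and $\eta=1/3$ for $k=4$ \cite{RSZ18}, and Solymosi and Zahl \cite{SZ24} raised the first value to $2/7$ for real sets.
Bays and Breuillard \cite{BB21} proved that some power saving exists in every dimension.
Chernikov, Peterzil, and Starchenko \cite{CPS24} made it explicit, with $\eta=1/3$ for real sets and all $k\ge4$.
None of these values is known to be optimal.

There are two obstacles to a larger saving; we give the details in Section~\ref{sec:app}.
First, the saving cannot exceed $1$, because the quadric $\sum_{i<j}x_ix_j=1$ has $\Omega(n^{k-2})$ points on a suitable product.
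Second, the polynomial
\begin{equation}\label{eq:parabola}
(x_1+x_2+\dots+x_k)^2-(x_1+2x_2+\dots+kx_k),
\end{equation}
which is not special, can have $\Omega(n^{k-3/2})$ zeros.
The reason is that it depends on only two linear forms, where \eqref{eq:special} depends on one.
In this paper we show that dependence on few linear forms, in suitable coordinates, is the \emph{only} thing that can keep the saving away from $1$.

We write $F_i$ for $\partial F/\partial x_i$.

\begin{definition}
Let $F\in\C[x_1,\dots,x_k]$ be irreducible, with $k\ge3$ and no $F_i$ identically zero.
Let $L$ be an algebraic closure of the function field of $Z(F)$, and let $L_i\subset L$ be the field of algebraic functions of $x_i$ alone.
The \emph{additive rank} $\rk(F)$ is the least dimension of the $\C$-linear span of $\xi_1F_1,\dots,\xi_kF_k$ in $L$, over all choices of nonzero $\xi_i\in L_i$.
\end{definition}

\begin{theorem}\label{thm:main}
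Let $F\in\C[x_1,\dots,x_k]$ be irreducible, with $k\ge3$ and no $F_i$ identically zero, and let $m\ge1$ be an integer.
Then at least one of the following holds.\\
(i) For all sets $A_1,\dots,A_k\subset\C$ of size $n$,
\[
|Z(F)\cap(A_1\times\dots\times A_k)|=O\left(n^{k-2+\frac{18}{m+7}}\right),
\]
with an implied constant that depends only on $k$ and $\deg F$.\\
(ii) We have $\rk(F)\le m$.
Consequently, there are linear forms $\ell_1,\dots,\ell_m$ and a proper subvariety $Z_0\subset Z(F)$ such that, near each point of $Z(F)\setminus Z_0$, the hypersurface $Z(F)$ is given by an equation
\[
G\big(\ell_1(u),\dots,\ell_m(u)\big)=0,\qquad u=(\varphi_1(x_1),\dots,\varphi_k(x_k)),
\]
where $G$ is analytic and the $\varphi_i$ are one-to-one and analytic.
\end{theorem}

In other words, the bound $O(n^{k-2+\varepsilon})$ holds whenever $\rk(F)>18/\varepsilon$.
This threshold depends neither on $k$ nor on the degree.
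The exponent $k-2$ cannot be lowered, since the quadric above has additive rank at least $k-2$.
When $\rk(F)=1$, the equation in $(ii)$ reduces to \eqref{eq:special}.
The theorem is a statement about many variables: its saving exceeds $1/3$ once $m\ge21$, and it gives nothing new for $k=3$ or $k=4$.

\paragraph{Discussion.}
Theorem~\ref{thm:main} is a counterpart, for arbitrary sets, of the dimension growth theorem of Diophantine geometry.
In the affine form due to Vermeulen \cite{V23}, that theorem says that an irreducible hypersurface over $\Q$ of degree at least four has $O(n^{k-2+\varepsilon})$ integer points in $[-n,n]^k$, unless it is a cylinder over a curve.
We get the same exponent with no assumption on the sets.
The price is that we must allow a change of each coordinate, and cylinders over a base of dimension $O(1/\varepsilon)$.

The proof does not reduce the problem to point-curve incidences in the plane.
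We split a typical solution into two blocks $(a,b)$, and we pick a second solution $(a',b)$ such that every coordinate of $a'$ is close to the corresponding coordinate of $a$.
We then study the field $B$ of algebraic functions that take the same value at $a$ and $a'$.
A counting argument shows that $B$ has bounded transcendence degree, and that the equation $F=0$ involves $a$ only through $B$.
A second counting argument shows that $B$ is closed under taking ratios of partial derivatives.
This produces commuting vector fields, and straightening them gives the linear forms.

Several tools come from earlier work.
The use of nearby solutions is the proximity method of Solymosi and Zahl \cite{SZ24}.
To make sense of proximity in $\C$ we partition each $A_i$ separately, as Solymosi and De Zeeuw \cite{SZ15} did for curves.
We count with Hrushovski's coarse dimension \cite{H13}, in the form presented in \cite{BB21}.
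A loss of order $1/m$ in the exponent is familiar from the incidence bounds of Fox et al.\ \cite{FPSSZ17} in $\R^m$, and the final passage from differential identities to a local normal form is in the spirit of \cite[Section 3]{RSZ18}.

\paragraph{Applications.}
The additive rank of a symmetric polynomial turns out to be either $1$ or at least $k-2$.
For such polynomials we therefore get the Elekes-Szab\'o theorem with its original exceptional form and an asymptotically optimal exponent.

\begin{corollary}\label{cor:sym}
Let $F\in\C[x_1,\dots,x_k]$ be irreducible and symmetric, with $k\ge3$.
Either $Z(F)$ has the form \eqref{eq:special} near every point outside a proper subvariety, or
\[
|Z(F)\cap(A_1\times\dots\times A_k)|=O\left(n^{k-2+18/k}\right)
\]
for all $A_1,\dots,A_k\subset\C$ of size $n$.
\end{corollary}

Next we turn to expansion.
Raz and Shem-Tov \cite{RS20}, extending the case $k=3$ from \cite{RSZ18}, proved the following.
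If $f\in\R[x_1,\dots,x_k]$ depends on all of its $k\ge3$ variables, then $|f(A_1\times\dots\times A_k)|=\Omega(n^{3/2})$ for all real sets of size $n$, unless
\begin{equation}\label{eq:forms}
f=h(p_1(x_1)+\dots+p_k(x_k))\quad\text{or}\quad f=h(p_1(x_1)\cdots p_k(x_k))
\end{equation}
for univariate real polynomials $h,p_i$.
Jahn and Raz \cite{JR25} obtained the exponent $\frac{5r-4}{2r}-\varepsilon$ when the coefficients of $f$ with respect to some variable have transcendence degree $r$; this improves on $3/2$ when $r\ge3$.
For two variables Elekes conjectured the exponent $2-\varepsilon$, which Pohoata \cite{P26} has recently disproved.
We show that this exponent is nevertheless the right one in the limit of many variables.

\begin{corollary}\label{cor:ER}
Let $f\in\C[x_1,\dots,x_k]$ depend on all of its $k\ge3$ variables, and let $A_1,\dots,A_k\subset\C$ have size $n$.\\
(a) If $\rk(x_{k+1}-f)>m$, then $|f(A_1\times\dots\times A_k)|=\Omega(n^{2-18/(m+7)})$.\\
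(b) If $f$ is real, symmetric, and not of the form \eqref{eq:forms}, then
\[|f(A_1\times\dots\times A_k)|=\Omega(n^{2-18/k}).\]
\end{corollary}

For example, $\sum_{i<j}x_ix_j$ has $r=2$, it satisfies (b), and it takes $O(n^2)$ values on $\{1,\dots,n\}^k$.

Our last application concerns points on a curve.
It was shown in \cite{RSZ18} that $n$ points on a curve in $\C^3$ with no planar or quartic component span $O(n^{8/3})$ coplanar quadruples.
Makhul and Swanepoel \cite{MS26} recently classified the real curves in dimension $d$ on which $n$ points can determine $\Theta(n^d)$ hyperplanes with $d+1$ points each; the savings available for the other curves are $2/7$ and $1/3$.
For irreducible curves we determine the correct exponent as $d\to\infty$.
A tuple is \emph{proper} if its points are distinct.

\begin{theorem}\label{thm:curves}
Let $\Gamma\subset\C^d$ be an irreducible algebraic curve that does not lie in a hyperplane, with $\deg\Gamma\ne d+1$.
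Then any $n$ points of $\Gamma$ span $O(n^{d-1+18/d})$ proper cohyperplanar $(d+1)$-tuples, with an implied constant that depends only on $d$ and $\deg\Gamma$.
For each $d\ge2$ there is such a curve on which $\Omega(n^{d-1})$ tuples occur.
\end{theorem}

Section~\ref{sec:proof} reduces Theorem~\ref{thm:main} to Proposition~\ref{prop:key}, which we prove in Section~\ref{sec:key}.
Section~\ref{sec:app} contains the proofs of the applications and the constructions.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Setup}

We first check that $\rk(F)\le m$ implies the local form in $(ii)$.
Choose $\xi_i$ that realize the rank.
Near any point of $Z(F)$ outside a proper subvariety, the gradient of $F$ is nonzero, and the $\xi_i$ have analytic nonvanishing branches for which the functions $\xi_iF_i$ satisfy the same linear relations as in $L$.
Put $u_i=\varphi_i(x_i):=\int dx_i/\xi_i$.
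Then $dF=\sum_i\xi_iF_i\,du_i$, so along $Z(F)$ the form $dF$ stays in the span of $m$ constant forms $d\ell_1(u),\dots,d\ell_m(u)$.
Hence every constant vector field in the common kernel of the $\ell_j$ is tangent to $Z(F)$, and this gives the equation in $(ii)$.
If $m=1$, the equation says that $\ell_1(u)$ is constant.
All coefficients of $\ell_1$ are nonzero, because each $F_i$ is nonzero in $L$, so an affine change of each $\varphi_i$ gives \eqref{eq:special}.

It remains to prove $(i)$ when $\rk(F)>m$.
Put $\tau:=18/(m+7)$.
By the Schwartz-Zippel lemma we may assume that $\tau<1$.
Fix $\rho$ such that
\begin{equation}\label{eq:rho}
0<\rho<\frac\tau2\qquad\text{and}\qquad \frac{9(1-\tau+\rho)}{\rho}+2<m+1.
\end{equation}
This is possible because the left side of the second inequality equals $m$ at $\rho=\tau/2$.

\subsection{Cells}

We will divide each $A_i$ into cells of at most $n^\rho$ points, and regard two points in the same cell as close.
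For real sets one could take intervals. In general we identify $\C$ with $\R^2$ and use two standard results.
By Guth and Katz \cite{GK15}, for $n$ points in $\R^2$ and $q\ge1$ there is a nonzero polynomial $P$ of degree $O(\sqrt q)$ such that each component of $\R^2\setminus Z(P)$ contains at most $n/q$ of the points.
By Barone and Basu \cite{BaBa12}, on a real variety of dimension $e$ and bounded complexity, the sign conditions of a bounded number of polynomials of degree at most $E$ have $O(E^e)$ connected components in total.

\begin{lemma}\label{lem:cells}
Let $1\le q\le n$.
Every set $A\subset\C$ of size $n$ can be covered by disjoint subsets of $\C$, called its cells, each containing at most $n/q$ points of $A$, so that the following holds.
For any such sets $A_1,\dots,A_p$, an irreducible variety $Y\subset\C^p$ of dimension $e$ meets $O(q^e)$ of the products $Q_1\times\dots\times Q_p$, where $Q_i$ is a cell of $A_i$.
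The implied constant depends only on $p$ and $\deg Y$.
\end{lemma}

\begin{proof}
Let $P$ be a square-free partitioning polynomial for $A$.
The real zero set $Z(P)$ has $O(q)$ points where the gradient of $P$ vanishes, and the rest of it is a one-dimensional manifold with $O(q)$ components.
Along each component, group the points of $A$ into consecutive runs of $\lfloor n/q\rfloor$ points, with possibly one shorter run.
There are $O(q)$ runs, and they span disjoint compact arcs or single points.
The cells of $A$ are these arcs and points, the points of $Z(P)$ where the gradient vanishes, and the components of $\R^2\setminus Z(P)$.
Call a point \emph{marked} if it is a cell or an endpoint of one of the arcs.
There are $O(q)$ marked points.

We prove the bound by induction on $p$, the case $p=0$ being trivial.
If some coordinate is constant on $Y$, its value lies in at most one cell, and we may drop that coordinate.
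Otherwise, each slice $Y\cap\{z_i=\zeta\}$ has a bounded number of components, of dimension $e-1$ and bounded degree.
By induction, $O(q\cdot q^{e-1})$ products contain a point of $Y$ that has a marked coordinate.

Let $Q$ be any other product that meets $Y$.
Let $P_i$ be the polynomial chosen for $A_i$, and let $\Sigma$ be the set of points of $Y$ at which the $P_i(z_i)$ have the same signs as on $Q$.
Then $Y\cap Q$ is closed in $\Sigma$.
It is also open in $\Sigma$, because it contains no point with a marked coordinate, and an arc without its endpoints is open in $Z(P_i)$.
So $Q$ contains a connected component of a sign condition on $Y$.
The products are disjoint and $Y$ has real dimension $2e$, so there are $O((\sqrt q)^{2e})$ such $Q$.
\end{proof}

\subsection{Coarse dimension}\label{sec:coarse}

Suppose that $(i)$ fails for the polynomials of some fixed degree and of additive rank greater than $m$.
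Then there are such polynomials $F^{(\nu)}$, and sets $A_i^{(\nu)}$ of size $n_\nu\to\infty$, such that $F^{(\nu)}$ has at least $n_\nu^{k-2+\tau}$ zeros in $\prod_iA_i^{(\nu)}$.
Apply Lemma~\ref{lem:cells} with $q=n_\nu^{1-\rho}$, and let $\kappa_i^{(\nu)}:A_i^{(\nu)}\to A_i^{(\nu)}$ send each point to a fixed representative of its cell.

We pass to the ultraproduct along a nonprincipal ultrafilter.
This gives an algebraically closed field $K$, sets $A_i\subset K$, maps $\kappa_i$, and an irreducible polynomial $F$ over $K$ that involves every variable.
Let $K_0\subset K$ be the algebraic closure of the field generated by the coefficients of $F$.
For $C\subset K$, we write $\acl(C)$ for the algebraic closure of the field $K_0(C)$, and $\trd(u/C)$ for the transcendence degree of a tuple $u$ over it.
Juxtaposition denotes union, and we omit $C$ when it is empty.

\emph{It suffices to show that $\rk(F)\le m$ after some embedding of $K_0$ in $\C$.}
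Indeed, $\rk(F)\le m$ holds if and only if there are nonzero bivariate polynomials $H_i$ and a linear subspace $W\subset\C^k$ of dimension at most $m$ for which the set
\[
\{y\in Z(F)\mid \text{there are }\xi_i\ne0\text{ with }H_i(y_i,\xi_i)=0\text{ and }(\xi_iF_i(y))_i\in W\}
\]
has dimension $k-1$.
Once the degrees of the $H_i$ are bounded, this is a constructible condition over $\Q$ on the coefficients of $F$.
It would therefore hold for $F$ over $K$, and hence for some $F^{(\nu)}$, a contradiction.

We now recall coarse dimension from \cite[Section 2.1]{BB21}.
We work in a countable language that contains the field operations, the $A_i$, the $\kappa_i$, and constants for $K_0$, enlarged as in \cite{BB21} to make coarse dimension continuous.
If $X$ is the ultraproduct of sets $X^{(\nu)}$, then $\delta(X)$ is the ultralimit of $\log|X^{(\nu)}|/\log n_\nu$.
For a tuple $u$ and a countable set $C$, we let $\delta(u/C)$ be the infimum of $\delta(X)$ over the $C$-definable sets $X$ that contain $u$.
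Informally, there are $n^{\delta(u/C)}$ choices for $u$ once $C$ is known.
The following properties are standard.
\begin{itemize}
\item[(D1)] $\delta(uv/C)=\delta(u/C)+\delta(v/Cu)$, and enlarging $C$ does not increase $\delta(u/C)$.
\item[(D2)] $\delta(u/\acl(C))=\delta(u/C)$, and $\delta(u/C)=0$ if $u$ is algebraic or definable over $C$.
\item[(D3)] A nonempty set $X$ definable without parameters contains a point $u$ with $\delta(u)=\delta(X)$.
Every tuple $u$ has an \emph{independent copy} over $C$, that is, a tuple $u'$ of the same type over $C$ with $\delta(u'/Cu)=\delta(u/C)$.
\end{itemize}
Let $u\in\prod_{i\in I}A_i$, and let $\kappa(u)$ be obtained by applying $\kappa_i$ in each coordinate.
Adding one coordinate at a time, (D1) and (D2) give
\begin{equation}\label{eq:SZ}
\delta(u/C)\le\trd(u/C)\qquad\text{and}\qquad \delta(u/C\kappa(u))\le\rho\trd(u/C).
\end{equation}
The smallest variety over $\acl(C)$ that contains $u$ is an ultraproduct of irreducible complex varieties of dimension $\trd(u/C)$ and bounded degree.
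So Lemma~\ref{lem:cells} gives $\delta(\kappa(u)/C)\le(1-\rho)\trd(u/C)$, and hence
\begin{equation}\label{eq:cut}
\delta(u/C\kappa(u))\ge\delta(u/C)-(1-\rho)\trd(u/C).
\end{equation}

By (D3) we can fix a point $x\in Z(F)\cap\prod_iA_i$ with
\[\delta(x)\ge k-2+\tau.\]
By \eqref{eq:SZ} we have $\trd(x)=k-1$, so $x$ is a generic point of $Z(F)$ over $K_0$.
Since $F$ involves every variable, any $k-1$ coordinates of $x$ are algebraically independent over $K_0$.

\subsection{Splitting the variables}

For $I\subset\{1,\dots,k\}$ with complement $I^c$, write $x_I=(x_i)_{i\in I}$ and put
\[
h(I):=|I|-\delta(x_I),\qquad g(I):=\rho|I|-\delta(x_I/x_{I^c}\,\kappa(x_I)).
\]
Thus $h(I)$ measures how sparse the values of $x_I$ are in the whole product, and $g(I)$ measures how sparse they are in one product of cells, when the other variables are fixed.

Both functions are nondecreasing in $I$, and hence nonnegative.
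Indeed, for $I'\subset I$, (D1) and \eqref{eq:SZ} give $\delta(x_I)\le\delta(x_{I'})+|I\setminus I'|$ and
\[
\delta(x_I/x_{I^c}\,\kappa(x_I))\le\rho|I\setminus I'|+\delta(x_{I'}/x_{(I')^c}\,\kappa(x_{I'})).
\]

\begin{definition}
A nonempty proper subset $I\subset\{1,\dots,k\}$ is \emph{light} if $g(I)\le g(I^c)$ and $h(I)\le h(I^c)$.
\end{definition}

\begin{lemma}\label{lem:light}
(a) All but at most two indices are covered by at most three light sets.\\
(b) If $I$ is light, then $g(I)+h(I)\le1-\tau+\rho<1$.
\end{lemma}

\begin{proof}
(a) Let $p\le k$ be the largest index with $g(\{1,\dots,p-1\})\le g(\{p,\dots,k\})$; the index $1$ has this property.
Then $g(I)\le g(I^c)$ for $I=\{1,\dots,p-1\}$ and, by maximality, for $I=\{p+1,\dots,k\}$.
By monotonicity the same holds for every interval that avoids $p$.
Define $p'$ in the same way for $h$.
Removing $p$ and $p'$ leaves at most three intervals, and each of them is light.

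(b) We have $\delta(x_I/x_{I^c})=\delta(x)-\delta(x_{I^c})\ge|I|-2+\tau+h(I^c)$ and $\trd(x_I/x_{I^c})=|I|-1$.
So \eqref{eq:cut} gives $g(I)\le1-\tau+\rho-h(I^c)$, and $h(I^c)\ge h(I)$.
\end{proof}

Fix an embedding of the countable field $\acl(x)$ in $\C$.
Through it we may view $F$ as a complex polynomial, and $x$ as a smooth complex point of $Z(F)$.
The heart of the proof is the following statement.

\begin{proposition}\label{prop:key}
Let $I$ be light.
Then there are nonzero germs $\xi_i$ of algebraic functions of one variable at $x_i$, for $i\in I$, such that the germs of the functions $\xi_i(y_i)F_i(y)$ on $Z(F)$ at $x$ span a $\C$-vector space of dimension at most $3g(I)/\rho$.
\end{proposition}

Apply the proposition to the disjoint light intervals found in Lemma~\ref{lem:light}(a), and put $\xi_i=1$ for the remaining indices.
The germs $\xi_i$ generate a finite extension of the function field of $Z(F)$, which embeds in $L$.
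By Lemma~\ref{lem:light}(b) and \eqref{eq:rho},
\[
\rk(F)\le3\cdot\frac{3(1-\tau+\rho)}{\rho}+2<m+1.
\]
As explained in Section~\ref{sec:coarse}, this proves Theorem~\ref{thm:main}. \hfill$\square$

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

Throughout this section we write $J=I^c$, $a=x_I$, $b=x_J$, and $g=g(I)$.
We work in $K$ until Section~\ref{sec:linear}.

\subsection{The fields \texorpdfstring{$B_D$}{B}}

Call a finite set $D\subset K$ \emph{tight} if every finite $D'\supset D$ with $\delta(a/D')=\delta(a/D)$ satisfies $\trd(a/D')=\trd(a/D)$.
Any finite set can be enlarged to a tight one without changing $\delta(a/D)$: among all such enlargements, take one that minimizes $\trd(a/D)$.
Define the algebraically closed field
\[
B_D:=\acl(a)\cap\acl(D).
\]

\begin{lemma}\label{lem:tight}
If $D$ is tight and $a'$ is an independent copy of $a$ over $\acl(D)$, then $B_D=\acl(a)\cap\acl(a')$.
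\end{lemma}

\begin{proof}
The tuples $a$ and $a'$ have the same type over $\acl(D)$, so $B_D\subset\acl(a')$.
Conversely, $\delta(a'/Da)=\delta(a'/D)$, so (D1) gives $\delta(a/Da')=\delta(a/D)$.
By tightness, $a$ is algebraically independent from $a'$ over $\acl(D)$.
Hence $\acl(a)\cap\acl(a')\subset\acl(D)$.
\end{proof}

Fix a tight set $D_0$ that contains $b$ and $\kappa(a)$, with
\[\delta(a/D_0)=\delta(a/b\,\kappa(a))=\rho|I|-g.\]
The next lemma says that the equation $F(a,b)=0$ involves $a$ only through $B_{D_0}$.

\begin{lemma}\label{lem:factor}
The coordinates of $b$ are algebraically dependent over $B_{D_0}$.
\end{lemma}

\begin{proof}
Let $a'$ be an independent copy of $a$ over $\acl(D_0)$.
Then $F(a',b)=0$ and $\kappa(a')=\kappa(a)$.
Therefore $\delta(a'/a)\le\rho|I|$, while $\delta(a'/ab)\ge\delta(a'/aD_0)=\rho|I|-g$.
Expanding $\delta(a'b/a)$ in two ways, we get
\[
\delta(b/aa')=\delta(b/a)+\delta(a'/ab)-\delta(a'/a)\ge\delta(b/a)-g\ge|J|-2+\tau-g.
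\]
Suppose that $\trd(b/aa')\le|J|-2$.
Then \eqref{eq:cut} gives
\[
\rho|J|-g(J)=\delta(b/a\,\kappa(b))\ge\delta(b/aa'\kappa(b))\ge\rho|J|+\tau-2\rho-g.
\]
Since $2\rho<\tau$, this means that $g(J)<g(I)$, contrary to the lightness of $I$.

Hence $\trd(b/aa')=|J|-1$.
The polynomials over $\acl(aa')$ that vanish at $b$ are thus the multiples of one irreducible polynomial $P$, which we scale so that some coefficient equals $1$.
Now $P$ divides the nonzero polynomial $F(a,\cdot)$, which is defined over the algebraically closed field $\acl(a)$.
So the coefficients of $P$ lie in $\acl(a)$.
For the same reason they lie in $\acl(a')$, and by Lemma~\ref{lem:tight} they lie in $B_{D_0}$.
\end{proof}

\subsection{Derivatives}

The coordinates of $a$ are algebraically independent over $K_0$.
For $i\in I$, let $\partial_i$ be the unique extension of $\partial/\partial a_i$ to a derivation of $\acl(a)$.
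We say that a pair $(T,D)$ is \emph{admissible} if $T\subset I$, the set $D$ is tight and contains $D_0$ and $a_T$, and
\begin{equation}\label{eq:adm}
\delta(a/D)\ge\rho|I\setminus T|-g.
\end{equation}
For instance, $(\emptyset,D_0)$ is admissible.

\begin{lemma}\label{lem:ratio}
Let $(T,D)$ be admissible, let $i\in I$, and let $u,v\in B_D$ with $\partial_iv\ne0$.
Then $\partial_iu/\partial_iv\in B_D$.
\end{lemma}

\begin{proof}
Let $a'$ be an independent copy of $a$ over $\acl(D)$, so that $\kappa(a')=\kappa(a)$ and $a'_T=a_T$.
Let $\tilde a$ and $\tilde a'$ be obtained from $a$ and $a'$ by deleting the $i$-th coordinate, and put $N=|I\setminus(T\cup\{i\})|$.
By \eqref{eq:SZ},
\[
\delta(\tilde a'/\tilde a)\le\rho N\qquad\text{and}\qquad\delta(a_i'/a)\le\rho\,(|I\setminus T|-N).
\]
Since $\delta(a'/a)\ge\delta(a/D)$, the second bound and \eqref{eq:adm} give $\delta(\tilde a'/a)\ge\rho N-g$.
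By (D1) and Lemma~\ref{lem:light}(b), it follows that
\begin{align*}
\delta(a_i/\tilde a\tilde a')&=\delta(a)+\delta(\tilde a'/a)-\delta(\tilde a)-\delta(\tilde a'/\tilde a)\\
&\ge(|I|-h(I))+(\rho N-g)-(|I|-1)-\rho N=1-h(I)-g>0.
\end{align*}
Hence $a_i\notin\acl(\tilde a\tilde a')$.

So there is a $K_0$-derivation $\partial$ of $\acl(aa')$ that vanishes on $\tilde a$ and $\tilde a'$ and has $\partial a_i=1$.
On $\acl(a)$ it equals $\partial_i$.
On $\acl(a')$ it equals $(\partial a_i')\,\partial_i'$, where $\partial_i'$ is the derivation of $\acl(a')$ that extends $\partial/\partial a_i'$.
By Lemma~\ref{lem:tight}, $u$ and $v$ belong to both fields, and so
\[
\frac{\partial_iu}{\partial_iv}=\frac{\partial u}{\partial v}=\frac{\partial_i'u}{\partial_i'v}\in\acl(a)\cap\acl(a')=B_D.\qedhere
\]
\end{proof}

Lemma~\ref{lem:ratio} controls the derivatives up to a common factor.
To control the factor as well, we add a bounded number of coordinates of $a$ to $D_0$.

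\begin{lemma}\label{lem:field}
There is an algebraically closed field $B$ with $B_{D_0}\subset B\subset\acl(a)$ that has the following properties.\\
(a) The transcendence degree of $B$ over $K_0$ is at most $3g/\rho$.\\
(b) For $i\in I$ and $u,v\in B$ with $\partial_iv\ne0$, we have $\partial_iu/\partial_iv\in B$.\\
(c) For $i\in I$ and $u\in B$, we have $\partial_iu\in\acl(Ba_i)$.\\
(d) If $i\ne l$ and $a_i,a_l\notin B$, then $a_i$ and $a_l$ are algebraically independent over $B$.
\end{lemma}

\begin{proof}
For an admissible pair $(T,D)$, let $r$ be the transcendence degree of $B_D$ over $K_0$, and let $s$ be the number of indices $i$ with $a_i\in B_D$.
By \eqref{eq:SZ},
\[\delta(a/D)\le\rho\trd(a/D)\le\rho\trd(a/B_D)=\rho(|I|-r).\]
Comparing this with \eqref{eq:adm}, we get
\begin{equation}\label{eq:rs}
s\le r\le|T|+g/\rho.
\end{equation}

If $a_i\notin B_D$, a \emph{move at $i$} replaces $(T,D)$ by $(T\cup\{i\},D')$, where $D'\supset D\cup\{a_i\}$ is tight and $\delta(a/D')=\delta(a/Da_i)$.
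The new pair is admissible, since $\delta(a_i/D)\le\rho$.
As $B_{D'}\supset\acl(B_Da_i)$, each of $r$ and $s$ increases by at least $1$.
Call the move \emph{productive} if $r+s$ increases by at least $3$.

Starting from $(\emptyset,D_0)$, make productive moves for as long as possible.
Let $(T,D)$ be the final pair, and put $B=B_D$.
We have made $|T|$ moves, so \eqref{eq:rs} gives
\[3|T|\le r+s\le2|T|+2g/\rho.\]
Thus $|T|\le2g/\rho$ and $r\le3g/\rho$, which is (a).
Property (b) is Lemma~\ref{lem:ratio}, and taking $v=a_i$ gives (c) when $a_i\in B$.

Now let $a_i\notin B$, and consider a move at $i$.
It is not productive, so $r$ and $s$ each increase by exactly $1$.
Hence $B_{D'}=\acl(Ba_i)$, and $a_i$ is the only coordinate of $a$ in $B_{D'}\setminus B$.
This proves (d).
Applying Lemma~\ref{lem:ratio} to $(T\cup\{i\},D')$ with $v=a_i$ proves (c).
\end{proof}

\subsection{Linearization}\label{sec:linear}

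Let $B$ be as in Lemma~\ref{lem:field}, let $\beta=(\beta_1,\dots,\beta_r)$ be a transcendence basis of $B$ over $K_0$, and let $S=\{i\in I\mid a_i\in B\}$.
By (b) and (c) we can write
\begin{equation}\label{eq:lambdaE}
\partial_i\beta=\lambda_iE_i,\qquad\text{with } E_i\in B^r\text{ and }0\ne\lambda_i\in\acl(\beta a_i).
\end{equation}

We now use the embedding of $\acl(x)$ in $\C$.
If a tuple $w$ is algebraically independent over $K_0$, then by the implicit function theorem each element of $\acl(w)$ is the value at $w$ of a unique analytic germ that is algebraic over $K_0$.
Such a germ vanishes identically if it vanishes at $w$, so identities between elements become identities between germs.
In this way $\beta$ defines a germ of a map $\Phi:(\C^I,a)\to(\C^r,\beta)$, and \eqref{eq:lambdaE} becomes
\begin{equation}\label{eq:ode}
\frac{\partial\Phi}{\partial y_i}(y)=X_i(\Phi(y),y_i),\qquad X_i(z,t):=\lambda_i(z,t)E_i(z).
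\end{equation}
For $i\in S$ the function $\lambda_i$ does not depend on $t$.
We regard $X_i(\cdot,t)$ as a vector field near $\beta\in\C^r$, with a parameter $t$ near $a_i$.

Let $i\ne l$.
By \eqref{eq:ode}, the equality of the mixed partial derivatives of $\Phi$ says that the Lie bracket of $X_i(\cdot,y_i)$ and $X_l(\cdot,y_l)$ vanishes at $\Phi(y)$.
By (d), the components of $\Phi$, together with the coordinates $y_j$ for $j\in\{i,l\}\setminus S$, are algebraically independent, so they define a submersion at the generic point $a$.
Therefore
\begin{equation}\label{eq:commute}
[X_i(\cdot,t),X_l(\cdot,t')]=0\qquad\text{for all $i\ne l$, all $t$ near $a_i$, and all $t'$ near $a_l$.}
\end{equation}

In particular, the fields $X_i(\cdot,a_i)$ commute with each other.
They span the tangent space, because $\Phi$ is a submersion.
Choose $r$ of them that form a basis, and take local coordinates $w$ on $(\C^r,\beta)$ for which these are the coordinate vector fields.
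A vector field that commutes with a spanning set of constant fields is constant.
So in the coordinates $w$, each $X_i(\cdot,a_i)$ is a constant vector $c_i\in\C^r$.

Let $i\notin S$.
Since $(\Phi,y_i)$ is a submersion, the vectors $c_l$ with $l\ne i$ already span $\C^r$.
By \eqref{eq:commute}, the field $X_i(\cdot,t)$ is then constant in the coordinates $w$, for every $t$.
Evaluating it at $z=\beta$, we find that it equals $\psi_i(t)c_i$, where
\[\psi_i(t):=\lambda_i(\beta,t)/\lambda_i(\beta,a_i)\]
is a nonvanishing algebraic germ.
For $i\in S$ the same holds with $\psi_i=1$.
So \eqref{eq:ode} takes the form
\begin{equation}\label{eq:straight}
\frac{\partial(w\circ\Phi)}{\partial y_i}=\psi_i(y_i)\,c_i\qquad(i\in I).
\end{equation}

Finally, by Lemma~\ref{lem:factor} there is a nonzero polynomial $P$ over $K_0$ with $P(\beta,b)=0$.
Choose one of least degree, so that its gradient at $(\beta,b)$ is nonzero.
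Then the function $P(\Phi(y_I),y_J)$ has nonzero gradient at $x$.
It vanishes on $Z(F)$ near $x$, since it is algebraic over $K_0$ and vanishes at the generic point $x$.
As $\nabla F(x)\ne0$, we conclude that near $x$
\[
F(y)=U(y)\,G\big(w(\Phi(y_I)),y_J\big),
\]
where $U$ is analytic and $G$ is $P$ expressed in the coordinates $w$.
Put $\xi_i:=1/\psi_i$.
By \eqref{eq:straight}, on $Z(F)$ we have
\[
\xi_i(y_i)F_i(y)=\sum_{j=1}^rc_{ij}\cdot U\frac{\partial G}{\partial w_j}\qquad(i\in I).
\]
The $c_{ij}$ are constants, so these germs lie in the span of $r\le3g/\rho$ fixed germs.
This proves Proposition~\ref{prop:key}. \hfill$\square$

\section{Symmetric polynomials and cohyperplanar tuples}\label{sec:app}

All three applications rest on the following gap in the possible values of the rank.

\begin{lemma}\label{lem:gap}
Let $F$ be as in Theorem~\ref{thm:main}, and suppose that $Z(F)$ is invariant under all permutations of the first $p$ coordinates.
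If $\rk(F)\le p-3$, then there are nonzero $\xi_i\in L_i$ with $\xi_1F_1=\dots=\xi_pF_p$ in $L$.
\end{lemma}

\begin{proof}
For $T\subset\{1,\dots,p\}$, let $R_T$ be the space of tuples $\theta\in\prod_iL_i$ that are supported on $T$ and satisfy $\sum_i\theta_iF_i=0$.
A permutation $\sigma$ of $\{1,\dots,p\}$ multiplies $F$ by a constant, and it extends to a $\C$-automorphism of $L$ that maps $L_i$ onto $L_{\sigma(i)}$.
So whether $R_T=0$ depends only on $|T|$.
Let $s+1$ be the least size for which $R_T\ne0$.
Then $1\le s\le\rk(F)\le p-3$.
When $|T|=s+1$, a nonzero element of $R_T$ has support exactly $T$.

Each $\theta\in R_T$ defines a $\C$-derivation of $L$ that sends $x_i$ to $\theta_i$.
Let $T\ne T'$ have size $s+1$, and let $\theta\in R_T$ and $\eta\in R_{T'}$ be nonzero.
The commutator of the two derivations sends $x_i$ to
\[\theta_i\frac{d\eta_i}{dx_i}-\eta_i\frac{d\theta_i}{dx_i}\in L_i.\]
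These values form an element of $R_{T\cap T'}=0$.
Hence $\theta_i/\eta_i$ is constant for $i\in T\cap T'$.
Every $i\le p$ lies in at least two sets of size $s+1$.
It follows that there is a nonzero $\xi_i\in L_i$, unique up to a constant factor, such that $\theta_i\in\C\xi_i$ whenever $\theta\in R_T$ and $|T|=s+1$.

Put $v_i=\xi_iF_i$.
Any $s$ of $v_1,\dots,v_p$ are linearly independent over $\C$, and any $s+1$ are dependent, so they span a space $W$ of dimension $s$.
By the uniqueness of the $\xi_i$, an automorphism that extends the transposition $(1\,2)$ acts linearly on $W$, exchanges the lines $\C v_1$ and $\C v_2$, and preserves the lines $\C v_3,\dots,\C v_p$.
These last $p-2\ge s+1$ lines are in general position, so the action on $W$ is by a scalar.
Thus $\C v_1=\C v_2$, which forces $s=1$.
Rescaling the $\xi_i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
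The bound is trivial for $k\le18$.
For larger $k$, apply Theorem~\ref{thm:main} with $m=k-3$.
In case $(i)$ the exponent is less than $k-2+18/k$.
In case $(ii)$, Lemma~\ref{lem:gap} gives $\rk(F)=1$, and hence \eqref{eq:special}.
We have used only the symmetry of $Z(F)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ER}]
(a) Let $M$ be the size of the image, and put $\tau=18/(m+7)$.
The Schwartz-Zippel lemma gives $M=\Omega(n)$, so the image is covered by $O(M/n)$ sets of size $n$.
Apply Theorem~\ref{thm:main} to $x_{k+1}-f$, with each of these sets as $A_{k+1}$.
This gives $n^k=O((M/n)\,n^{k-1+\tau})$, as required.

(b) We may assume that $k>18$ and, by (a), that $\rk(x_{k+1}-f)\le k-3$.
Lemma~\ref{lem:gap} gives $\xi_1f_1=\dots=\xi_kf_k$.
Near a generic real point $x^0$ this holds for analytic nonvanishing branches, and we scale them so that $\xi_1(x_1^0)=1$.
Since $\xi_i(x_i)/\xi_j(x_j)=f_j(x)/f_i(x)$ is real for real $x$, all the $\xi_i$ are then real.
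So near $x^0$, the polynomial $f$ is a function of $\sum_i\varphi_i(x_i)$, where the $\varphi_i=\int dx_i/\xi_i$ are real and monotone.
Choose real sets whose images under the $\varphi_i$ are arithmetic progressions of length $n$ with a common difference.
Then $f$ takes $O(n)$ values on their product.
By the theorem of Raz and Shem-Tov, $f$ has the form \eqref{eq:forms}, a contradiction.
\end{proof}

For Theorem~\ref{thm:curves} we follow the projection argument of \cite[Section 4]{RSZ18}, and we use two known facts.
The first is \cite[Theorem 6.1]{RSZ16}: on an irreducible curve in $\C^2$ that is not a line or a cubic, $n$ points span $O(n^{11/6})$ proper collinear triples.
The second is the uniform position principle \cite[Chapter III, \S1]{ACGH85}.
It says that a generic hyperplane meets an irreducible curve of degree $\Delta$ spanning $\C^d$ in $\Delta$ distinct points, that any $d$ of them span the hyperplane, and that monodromy acts on them as the full symmetric group.

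\begin{proof}[Proof of Theorem~\ref{thm:curves}]
We prove the upper bound here, and give the example below.
Put $k=d+1$ and $\Delta=\deg\Gamma$.
If $\Delta\le d$ there are no proper cohyperplanar $k$-tuples, so assume that $\Delta\ge d+2$.

The cohyperplanar tuples are the zeros of a determinant that does not vanish identically on $\Gamma^k$, so they form a variety of pure dimension $d$.
Let $X$ be the union of those components that contain a proper tuple.
In a generic point of such a component, some $d$ of the entries are independent generic points of $\Gamma$.
The tuple therefore consists of distinct points of a generic hyperplane section.
By uniform position, $X$ is irreducible.

Let $\pi:\C^d\to\C$ be a nonzero linear function that is injective on the given $n$ points.
It has finite fibers on $\Gamma$.
Applying $\pi$ to each entry maps $X$ onto a dense subset of an irreducible symmetric hypersurface $Z(F)\subset\C^k$, whose degree is bounded in terms of $d$ and $\Delta$.
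Corollary~\ref{cor:sym} gives the required bound, unless $Z(F)$ has the form \eqref{eq:special} outside a proper subvariety.

In the latter case, near a generic point $(p_1,\dots,p_k)$, the variety $X$ is given by an equation $\sum_i\varphi_i(\pi(q_i))=0$.
Keep $p_4,\dots,p_k$ fixed, and choose $n$ points near each of $p_1,p_2,p_3$ whose values under $\varphi_i\circ\pi$ form arithmetic progressions with a common difference, centered at the value of $p_i$.
This gives $\Omega(n^2)$ triples that lie in a hyperplane together with $p_4,\dots,p_k$.
Now project from the span of these $d-2$ points to a plane.
The generic hyperplane through $p_1,\dots,p_k$ maps to a generic line.
By uniform position, its other $\Delta-d+2$ points on $\Gamma$ have distinct images.
So the image of $\Gamma$ is an irreducible curve of degree $\Delta-d+2\ge4$, on which $3n$ points span $\Omega(n^2)$ proper collinear triples.
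For large $n$ this contradicts \cite[Theorem 6.1]{RSZ16}.
\end{proof}

\paragraph{Constructions.}
Let $k\ge4$ and $\sigma=x_1+\dots+x_k$.
The form $\sum_{i<j}x_ix_j$ takes $O(n^2)$ values on $\{1,\dots,n\}^k$, so it takes some value $N>0$ at least $\Omega(n^{k-2})$ times.
Hence $F=\sum_{i<j}x_ix_j-1$ has $\Omega(n^{k-2})$ zeros in $A^k$, where $A=N^{-1/2}\{1,\dots,n\}$.
If $F$ were special, then on $Z(F)$ the ratio $F_1/F_2=(\sigma-x_1)/(\sigma-x_2)$, and therefore $\sigma$, would locally be a function of $x_1$ and $x_2$.
This is false, since $x_3+x_4$ is not constant when only $x_3$ and $x_4$ move.
By Lemma~\ref{lem:gap}, $\rk(F)\ge k-2$.
So the exponent $k-2$ cannot be lowered in Theorem~\ref{thm:main} or in Corollary~\ref{cor:sym}.

For Theorem~\ref{thm:curves}, take the curve
\[t\mapsto(t,t^2,\dots,t^{d-1},t^{d+2}-t^d),\]
which has degree $d+2$.
The determinant that expresses cohyperplanarity of $d+1$ of its points is the Vandermonde determinant times $\sum_{i\le j}t_it_j-1$.
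The same pigeonhole argument, applied to tuples of distinct integers, gives $n$ points that span $\Omega(n^{d-1})$ proper cohyperplanar tuples.

The polynomial \eqref{eq:parabola} is a variant of an example of Makhul et al.\ \cite{MRWZ20}.
For any $x_3,\dots,x_k\in\{1,\dots,n\}$ and any positive integer $j\le\sqrt n$, the equations $\sigma=j$ and $\sum_iix_i=j^2$ have an integer solution $x_1,x_2=O(n)$.
This gives $\Omega(n^{k-3/2})$ zeros in a product of sets of size $O(n)$.
Here $F_i=2\sigma-i$, so the rank is at most $2$, and the argument used for the quadric shows that $F$ is not special.
Thus Corollary~\ref{cor:sym} fails without symmetry, and forms more general than \eqref{eq:special} are needed in Theorem~\ref{thm:main}$(ii)$.

We do not know whether there is a single $m$ such that $\rk(F)>m$ implies the bound $O(n^{k-2+\varepsilon})$ for every $\varepsilon>0$.

\begin{thebibliography}{99}

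\bibitem{ACGH85}
E. Arbarello, M. Cornalba, P. A. Griffiths, and J. Harris,
\emph{Geometry of Algebraic Curves, Volume I},
Springer-Verlag, New York, 1985.

\bibitem{BaBa12}
S. Barone and S. Basu,
Refined bounds on the number of connected components of sign conditions on a variety,
\emph{Discrete Comput. Geom.} {\bf 47} (2012), 577--597.

\bibitem{BB21}
M. Bays and E. Breuillard,
Projective geometries arising from Elekes-Szab\'o problems,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 54} (2021), 627--681.

\bibitem{CPS24}
A. Chernikov, Y. Peterzil, and S. Starchenko,
Model-theoretic Elekes-Szab\'o for stable and o-minimal hypergraphs,
\emph{Duke Math. J.} {\bf 173} (2024). Also in {\tt arXiv:2104.02235}.

\bibitem{ER00}
G. Elekes and L. R\'onyai,
A combinatorial problem on polynomials and rational functions,
\emph{J. Combinat. Theory Ser. A} {\bf 89} (2000), 1--20.

\bibitem{ES12}
G. Elekes and E. Szab\'o,
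How to find groups? (And how to use them in Erd\H os geometry?),
\emph{Combinatorica} {\bf 32} (2012), 537--571.

\bibitem{FPSSZ17}
J. Fox, J. Pach, A. Sheffer, A. Suk, and J. Zahl,
A semi-algebraic version of Zarankiewicz's problem,
\emph{J. Eur. Math. Soc.} {\bf 19} (2017), 1785--1810.

\bibitem{GK15}
L. Guth and N. H. Katz,
On the Erd\H os distinct distances problem in the plane,
\emph{Ann. of Math.} {\bf 181} (2015), 155--190.

\bibitem{H13}
E. Hrushovski,
On pseudo-finite dimensions,
\emph{Notre Dame J. Form. Log.} {\bf 54} (2013), 463--495.

\bibitem{JR25}
Y. Jahn and O. E. Raz,
Improved bound for the $k$-variate Elekes-R\'onyai theorem,
in {\tt arXiv:2511.04233} (2025).

\bibitem{MRWZ20}
M. Makhul, O. Roche-Newton, A. Warren, and F. de Zeeuw,
Constructions for the Elekes-Szab\'o and Elekes-R\'onyai problems,
\emph{Electron. J. Combin.} {\bf 27} (2020), P1.57.

\bibitem{MS26}
M. Makhul and K. J. Swanepoel,
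On sets with many determined $(d+1)$-rich hyperplanes,
in {\tt arXiv:2612.48916}.

\bibitem{P26}
C. Pohoata,
Split primes and the Elekes-R\'onyai problem,
in {\tt arXiv:2606.13619} (2026).

\bibitem{RSZ16}
O. E. Raz, M. Sharir, and F. de Zeeuw,
Polynomials vanishing on Cartesian products: The Elekes-Szab\'o Theorem revisited,
\emph{Duke Math. J.} {\bf 165} (2016), 3517--3566.

\bibitem{RSZ18}
O. E. Raz, M. Sharir, and F. de Zeeuw,
The Elekes-Szab\'o Theorem in four dimensions,
\emph{Israel J. Math.} {\bf 227} (2018), 663--690.

\bibitem{RS20}
O. E. Raz and Z. Shem-Tov,
Expanding polynomials: A generalization of the Elekes-R\'onyai theorem to $d$ variables,
\emph{Combinatorica} {\bf 40} (2020), 721--748.

\bibitem{SZ24}
J. Solymosi and J. Zahl,
Improved Elekes-Szab\'o type estimates using proximity,
\emph{J. Combinat. Theory Ser. A} {\bf 201} (2024), 105813.

\bibitem{SZ15}
J. Solymosi and F. de Zeeuw,
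Incidence bounds for complex algebraic curves on Cartesian products,
in {\tt arXiv:1502.05304} (2015).

\bibitem{V23}
F. Vermeulen,
Dimension growth for affine varieties,
in {\tt arXiv:2311.05433} (2023).

\end{thebibliography}
\end{document}
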